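\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Comp}{\operatorname{Comp}}
\newcommand{\ip}[2]{\langle {#1},{#2}\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{Kashin splittings spanned by the rows of a Hadamard matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there are Hadamard matrices of arbitrarily large order whose upper
and lower halves both span subspaces on which the $L_1$ and $L_2$ norms are
equivalent up to an absolute constant. Such a matrix exists in order $2n$ whenever
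a Hadamard matrix of order $n$ exists. This solves the problem of realizing
Kashin's orthogonal splitting by $\pm1$ vectors, for which the best known constant
was of order $\sqrt{\log n}\,(\log\log n)^{5/2}$. We also treat subspaces of small
proportional codimension and the space $L_2[0,1]$. All these results follow from an
uncertainty principle, free of logarithmic factors, for two arbitrary bounded
orthonormal systems matched by a random signed permutation.
\end{abstract}

\noindent
{\small \bf AMS 2020 Classification:}
{\small 46B07, 46B09, 60B20, 42C05, 15B34}

\noindent
{\small \bf Keywords:}
{\small Kashin splitting, Hadamard matrices, bounded orthonormal systems,
random permutations, compressible vectors, uncertainty principle.}

\section{Introduction and main results}

For a probability measure $\mu$ and a subspace $E$ of $L_2(\mu)$, put
$$
 \Delta(E)=\sup\bigl\{\norm{f}_2/\norm{f}_1 \ :\ f\in E,\ f\neq0\bigr\}.
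$$
We apply this definition to subspaces of $\R^N$ by taking the uniform probability
measure on the coordinates. Then $1\le\Delta(E)\le\sqrt N$. Kashin \cite{K1} (see
also \cite{Sz}) proved that for even $N$ there is a subspace $E\subset\R^N$ of
dimension $N/2$ such that both $\Delta(E)$ and $\Delta(E^\perp)$ are bounded by an
absolute constant. The pair $E,E^\perp$ is called a \emph{Kashin splitting}. Such
subspaces are basic objects in the local theory of Banach spaces, in the theory of
widths and in compressed sensing.

The classical proofs draw $E$ from the rotation invariant measure, and considerable
work has gone into finding splittings of a discrete nature. Anderson \cite{An}
obtained splittings spanned by integer vectors with exponentially large entries.
Schechtman \cite{Sch} showed that one may take for $E$ the row space of
$[\sqrt n\,I,\ B]$, where $n=N/2$ and $B$ is a random $n\times n$ sign matrix. If
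only one subspace is required, then it can be spanned by $\pm1$ vectors and have any
proportional dimension (see \cite{LPRTV,Sch}). These constructions, however, provide
no sign vectors in the orthogonal complement. This leads to the following question,
which to our knowledge goes back to Milman and Schechtman.

\medskip
\noindent
\emph{Is there a Kashin splitting in which both subspaces are spanned by $\pm1$
vectors? Can these vectors be mutually orthogonal, that is, be the rows of a
Hadamard matrix?}
\medskip

The strongest results so far were obtained by selecting functions from a fixed
uniformly bounded orthonormal system. Bourgain and Talagrand (see \cite{Ta}) showed
that a small proportion of any such system of size $N$ spans a subspace with
$\Delta\le C\sqrt{\log N\log\log N}$. Gu\'edon, Mendelson, Pajor and
Tomczak-Jaegermann \cite{GMPT1,GMPT2} divided the whole system into two parts, of
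sizes $N/2+O(\sqrt N)$, each spanning a subspace with
$$
 \Delta\le C\sqrt{\log N}\,(\log\log N)^{5/2}.
$$
For the Walsh system this answers the question up to a logarithmic factor. For that
system a factor $\sqrt{\log N}$ cannot be avoided, because every proportional set of
Walsh functions contains a coset of a subgroup of cardinality of order $\log N$.
This observation is due to Bourgain; a proof by Rodr\'iguez-Piazza is given in the
appendix of \cite{GMPT2}.

In this paper we answer both parts of the question affirmatively. The randomness in
our construction goes into the Hadamard matrix itself, while the division of its
rows stays fixed.

Throughout, $\pi$ is a uniformly distributed random permutation of
$[n]=\{1,\dots,n\}$, and $\xi_1,\dots,\xi_n$ are independent symmetric $\pm1$ random
variables, independent of $\pi$. If $H$ is a matrix with rows $H_1,\dots,H_n$, the
matrix with rows $\xi_1H_{\pi(1)},\dots,\xi_nH_{\pi(n)}$ will be called a
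\emph{random signed rearrangement} of $H$. Our first theorem says that it suffices
to insert such a rearrangement into Sylvester's doubling construction.

\begin{theorem}\label{th-half}
There is an absolute constant $C$ with the following property. Let $H$ be any
Hadamard matrix of order $n\ge2$ and let $G$ be a random signed rearrangement of
$H$. Then
$$
 \begin{pmatrix} H& G\\ H&-G\end{pmatrix}
$$
is a Hadamard matrix of order $2n$. With probability at least $1-n^{-2}$, the span
$E$ of its first $n$ rows and the span $E^\perp$ of its last $n$ rows satisfy
$$
 \Delta(E)\le C\qquad\text{and}\qquad\Delta(E^\perp)\le C.
$$
\end{theorem}

\noindent
{\bf Remark.} The theorem applies in all dimensions $N=2^k\ge4$. Under the Hadamard
conjecture it applies to all multiples of $8$. It says nothing about orders $N>4$
with $N\equiv4 \pmod 8$, and it does not give an explicit matrix.

\medskip

The next theorem allows the dimension to be an arbitrarily large proportion of $N$.

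\begin{theorem}\label{th-many}
Suppose that Hadamard matrices of orders $M\ge2$ and $n\ge2$ exist. Then there is a
Hadamard matrix of order $Mn$ whose rows are divided into $M$ groups of size $n$ in
such a way that, for each group, the span $E$ of all the rows outside this group
satisfies
$$
 \Delta(E)\le CM^{49},
$$
where $C$ is an absolute constant.
\end{theorem}

\noindent
{\bf Remark.} The point is that the bound does not depend on $n$. We have not tried
to optimize the exponent. Among all subspaces of this codimension the best possible
order is $\sqrt{M\log M}$, for large $n$ \cite{GG}.

\medskip

Krivine \cite{Kr} and Kashin \cite{K2} proved that $L_2[0,1]$ is an orthogonal sum of
two subspaces on which the $L_1$ and $L_2$ norms are equivalent. This decomposition
can also be realized by signs.

\begin{theorem}\label{th-inf}
There is a complete orthonormal system in $L_2[0,1]$, consisting of $\pm1$-valued
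functions, which is the disjoint union of two subsystems whose closed spans $E^+$ and
$E^-$ satisfy $\Delta(E^+)<\infty$ and $\Delta(E^-)<\infty$.
\end{theorem}

The three theorems above are consequences of the following uncertainty principle. By
a \emph{$K$-bounded system} we mean a finite sequence of real functions on a
probability space which is orthonormal in $L_2$ and bounded by $K\ge1$ in $L_\infty$.
No group structure is assumed.

\begin{theorem}\label{th-main}
There is an absolute constant $c>0$ with the following property. Let $n\ge2$ and
$\varepsilon\in(0,1/2]$. Let $(\varphi_i)_{i\le n}$ and $(\psi_i)_{i\le n}$ be
$K$-bounded systems, possibly on different probability spaces. Then, with
probability at least $1-n^{-1/\varepsilon}$, the inequality
$$
 \Bigl|\sum_{i=1}^n\xi_i\,\ip{f}{\varphi_i}\,\ip{g}{\psi_{\pi(i)}}\Bigr|\le\varepsilon
$$
holds simultaneously for all $f,g$ such that $\norm{f}_2,\norm{g}_2\le1$ and
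$\norm{f}_1,\norm{g}_1\le c\,\varepsilon^{48}/K$.
\end{theorem}

\noindent
{\bf Remarks.}
{\bf 1.} If $\sum a_i^2=1$, $f=\sum a_i\varphi_i$ and
$g=\sum a_i\xi_i\psi_{\pi(i)}$, then the sum in the theorem equals $1$. Taking
$\varepsilon=1/2$, we see that with probability at least $1-n^{-2}$ every $a\in\R^n$
satisfies
\begin{equation}\label{two-sums}
 \max\Bigl\{\Bigl\|\sum_{i=1}^n a_i\varphi_i\Bigr\|_1,\
 \Bigl\|\sum_{i=1}^n a_i\xi_i\psi_{\pi(i)}\Bigr\|_1\Bigr\}
 \ge\frac{c_1}{K}\Bigl(\sum_{i=1}^n a_i^2\Bigr)^{1/2},
\end{equation}
where $c_1\in(0,1)$ is an absolute constant.
\\
{\bf 2.} Both the signs and the permutation are needed. Let the two systems be the
Walsh system of size $n$. Without signs, \eqref{two-sums} fails for
$a=(1,\dots,1)$. Without the permutation, it fails for the indicator of a coset of
cardinality of order $\log n$ on which the signs are constant.
\\
{\bf 3.} For fixed $\varepsilon$, the exceptional probability cannot decay faster than
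every power of $n$. Indeed, a given subgroup of $k$ Walsh functions is fixed
pointwise, with all signs positive, with probability at least $(2n)^{-k}$, and the
$L_2$-normalized sum of these functions has $L_1$ norm $k^{-1/2}$.

\medskip

Let us indicate where the difficulty lies. As in \cite{K1,LPRT,RV,Sch}, one has to
deal with the vectors whose $L_1$ norm is much smaller than their $L_2$ norm. The
small coefficients of $f$ and $g$ are easily handled by the random signs. The large
coefficients may be spread over $\log n$ dyadic scales, each carrying little mass,
and an estimate which treats the scales separately loses a logarithm. The main
ingredient of our proof is Proposition~\ref{prop-key}, a deterministic statement
about a single system. It says that at the scale $s$ the large coefficients lie in a
small set, taken from a family much smaller than the family of all $s$-element sets,
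and that the errors are square summable over all scales. A random permutation matches
no two such sets to any significant extent.

For characters, a structural statement of this kind about one level set is Chang's
lemma \cite{Ch}. Encoding a set by a small part of it is the idea of the container
method, which originates in \cite{KW}. Our encoding uses Maurey's empirical method
\cite{Pi} (see also \cite{CS}). It is combined with a variational selection, carried
out from the largest coefficients downwards, which makes the set chosen at a given
scale depend only on the coefficients at this and earlier scales.

\section{Notation and preliminaries}\label{prel}

For functions, $\norm{\cdot}_p$ and $\ip{\cdot}{\cdot}$ denote the $L_p$ norm and the
inner product with respect to the underlying probability measure. For vectors of
coefficients $a,b\in\R^n$ we write $a\cdot b=\sum a_ib_i$ and $|a|=\sqrt{a\cdot a}$.
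The cardinality of a finite set $\sigma$ is also denoted by $|\sigma|$. The coordinate
projection onto $\R^\sigma$ is $P_\sigma$, and $\supp a=\{i: a_i\ne0\}$.

We use the estimate $\binom nk\le(en/k)^k$. We also use the standard volumetric bound:
for $0<\gamma\le1$, a Euclidean ball of radius $R$ in $\R^k$ contains a
$\gamma R$-net of cardinality at most $(3/\gamma)^k$.

\subsection{Bounded systems and compressible functions.}

Given a $K$-bounded system $(\varphi_i)_{i\le n}$, we write
$$
 Sa=\sum_{i=1}^na_i\varphi_i\quad(a\in\R^n),\qquad
 \widehat f=\bigl(\ip{f}{\varphi_i}\bigr)_{i\le n}\quad(f\in L_2).
$$
Then
\begin{equation}\label{basic}
 \norm{Sa}_2=|a|,\qquad|\widehat f\,|\le\norm{f}_2,\qquad
 \max_i|\widehat f_i|\le K\norm{f}_1 .
\end{equation}
For $\kappa>0$ we denote by $\Comp(\kappa)$ the set of all functions $f$ with
$\norm{f}_2\le1$ and $\norm{f}_1\le\kappa$. The probability space will be clear from
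the context. By H\"older's inequality, every function satisfies
\begin{equation}\label{holder}
 \norm{f}_{4/3}^2\le\norm{f}_1\norm{f}_2 .
\end{equation}

\subsection{Dyadic blocks.}

Let $u\in\R^n$ with $|u|\le1$. Arrange the indices so that $|u_i|$ is non-increasing,
breaking ties by the natural order. The position of an index in this arrangement is
its \emph{rank}, and $u^*_r$ is the absolute value of the coordinate of rank $r$.
Whenever $2^{j+1}\le n$, let $I_j(u)$ be the set of indices whose rank belongs to
$[2^j,2^{j+1})$. Thus $|I_j(u)|=2^j$, and $|u_i|\le u^*_{2^j}$ for $i\in I_j(u)$.
We have
\begin{equation}\label{ranks}
 (u_r^*)^2\le\frac1r\qquad\text{and}\qquad
 \sum_{j\ge1,\ 2^j\le n}2^j(u^*_{2^j})^2\le2 .
\end{equation}
The second inequality follows by comparing $u^*_{2^j}$ with the $2^{j-1}$ coordinates
whose ranks lie in $(2^{j-1},2^j]$.

\subsection{Three known inequalities.}

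The first two inequalities will be used in Section~\ref{sec-random}, and the third one
only in Section~\ref{sec-inf}.

\begin{lemma}[Contraction principle, {\cite[Theorem 4.12]{LT}}]\label{contraction}
Let $T\subset\R^n$ be bounded and let $F:\R\to\R$ be $L$-Lipschitz with $F(0)=0$. Then
$$
 \EE\sup_{t\in T}\Bigl|\sum_{i=1}^n\xi_iF(t_i)\Bigr|
 \le2L\,\EE\sup_{t\in T}\Bigl|\sum_{i=1}^n\xi_it_i\Bigr| .
$$
\end{lemma}

\begin{lemma}[Bounded differences, \cite{McD}]\label{differences}
Let $Z$ be a function of $\xi_1,\dots,\xi_n$ which changes by at most $d$ when one
sign is changed. Then $\PP(Z>\EE Z+t)\le\exp\bigl(-2t^2/(nd^2)\bigr)$ for every $t>0$.
\end{lemma}

Let $(w_i)_{i\ge0}$ be the Walsh system on $[0,1)$ in Paley's enumeration. Put
$D_0=\{0\}$ and $D_k=\{2^{k-1},\dots,2^k-1\}$ for $k\ge1$.

\begin{lemma}[Paley's inequality, \cite{Pa}]\label{paley}
For every $1<p<\infty$ there is a constant $C_p$ such that every finite sum
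$f=\sum_kf_k$, with $f_k$ in the span of $(w_i)_{i\in D_k}$, satisfies
$$
 \Bigl\|\Bigl(\sum_kf_k^2\Bigr)^{1/2}\Bigr\|_p\le C_p\norm{f}_p .
$$
\end{lemma}

\section{Random permutations and random signs}\label{sec-random}

The permutation and the signs play separate roles, and each of them enters through
one lemma. The first lemma will be applied to sets carrying large coefficients.

\begin{lemma}\label{lem-perm}
For all $A,B\subset[n]$ and every integer $k\ge1$,
$$
 \PP\bigl(|\pi(A)\cap B|\ge k\bigr)\le\Bigl(\frac{e|A||B|}{kn}\Bigr)^k .
$$
\end{lemma}

\begin{proof}
We may assume that $k\le\min\{|A|,|B|\}$. A given $k$-element subset of $A$ is mapped
into $B$ with probability $\binom{|B|}{k}/\binom nk\le(|B|/n)^k$, and there are at most
$(e|A|/k)^k$ such subsets.
\end{proof}

The second lemma controls truncated coefficients.

\begin{lemma}\label{lem-flat}
Let $(\varphi_i)_{i\le n}$ and $(\psi_i)_{i\le n}$ be $K$-bounded systems. Let
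$\theta,\kappa>0$ and $\chi(x)=\max\{-\theta,\min\{\theta,x\}\}$. Put
$$
 Z=\sup_{f,g\in\Comp(\kappa/K)}\
 \Bigl|\sum_{i=1}^n\xi_i\,\chi(\ip{f}{\varphi_i})\,\chi(\ip{g}{\psi_i})\Bigr| .
$$
Then for every $t>0$
$$
 \PP\bigl(Z>22\,\theta\sqrt{\kappa n}+t\bigr)\le\exp\Bigl(-\frac{t^2}{2n\theta^4}\Bigr).
$$
\end{lemma}

\begin{proof}
At almost every point of the probability space,
$$
 \EE\Bigl(\sum_i\xi_i\varphi_i\Bigr)^4\le3\Bigl(\sum_i\varphi_i^2\Bigr)^2
 \le3K^2n\sum_i\varphi_i^2 .
$$
Hence $\EE\norm{\sum_i\xi_i\varphi_i}_4\le3^{1/4}\sqrt{Kn}$. By \eqref{holder}, every
$f\in\Comp(\kappa/K)$ has $\norm{f}_{4/3}\le\sqrt{\kappa/K}$. Therefore
$$
 \EE\sup_{f\in\Comp(\kappa/K)}\Bigl|\sum_i\xi_i\ip{f}{\varphi_i}\Bigr|
 \le W:=3^{1/4}\sqrt{\kappa n},
$$
and the same bound holds for the second system.

The function $F(x)=\min\{x^2,4\theta^2\}/4$ is $\theta$-Lipschitz, and
$xy=F(x+y)-F(x-y)$ whenever $|x|,|y|\le\theta$. We apply Lemma~\ref{contraction} to
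$F$, then the triangle inequality, and then Lemma~\ref{contraction} to the
$1$-Lipschitz function $\chi$. This gives
\begin{align*}
 \EE Z&\le2\theta\sum_{\pm}\EE\sup_{f,g}
 \Bigl|\sum_i\xi_i\bigl(\chi(\ip{f}{\varphi_i})\pm\chi(\ip{g}{\psi_i})\bigr)\Bigr|\\
 &\le4\theta\,(2W+2W)\le22\,\theta\sqrt{\kappa n}.
\end{align*}
A change of one sign changes $Z$ by at most $2\theta^2$, so the result follows from
Lemma~\ref{differences}.
\end{proof}

\section{Hadamard matrices (proof of Theorems~\ref{th-half} and \ref{th-many})}

In this section and the next one we assume Theorem~\ref{th-main}, whose proof occupies
Sections~\ref{sec-main} and \ref{sec-key}. We use a block generalization of
Sylvester's construction (cf.\ \cite{Di}).

\begin{proof}[Proof of Theorems~\ref{th-half} and \ref{th-many}]
Let $H$ and $(q_{rt})_{r,t\le M}$ be Hadamard matrices of orders $n$ and $M$. Put
$G_1=H$, and let $G_2,\dots,G_M$ be independent random signed rearrangements of $H$.
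Consider the block matrix
$$
 \Gamma=(q_{rt}G_t)_{r,t\le M}.
$$
Its entries are $\pm1$. The $(r,r')$ block of $\Gamma\Gamma^{T}$ is
$n\sum_tq_{rt}q_{r't}\,I$, so $\Gamma$ is a Hadamard matrix. The $r$-th group of rows
is its $r$-th block row.

The rows of each $G_t$ form a $1$-bounded system on $[n]$ with the uniform measure,
and the vector of coefficients of $f\in\R^n$ in this system is $G_tf/n$. Let
$\kappa=cM^{-48}$, where $c$ is the constant of Theorem~\ref{th-main}. For $t<t'$ we
apply that theorem, conditionally on $G_t$, with $\varepsilon=1/M$. By the union
bound, with probability at least $1-\binom M2n^{-M}$ we have
\begin{equation}\label{pairs}
 |G_tf\cdot G_{t'}g|\le\frac{n^2}{M}
 \qquad\text{for all $t\ne t'$ and all $f,g\in\Comp(\kappa)$.}
\end{equation}
This probability is positive, since $\binom M2<2^M$.

Assume \eqref{pairs}. Let $x=(x_1,\dots,x_M)$, with $x_t\in\R^n$, be a nonzero vector
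in the span of the rows outside the $r$-th group. It is orthogonal to that group,
which means that
$$
 \sum_{t=1}^Mq_{rt}G_tx_t=0 .
$$
Normalize $x$ so that $\max_t\norm{x_t}_2=1$, and let the maximum be attained at
$t_0$. Then $\norm{x}_2\le1$, and
$$
 n^2=|G_{t_0}x_{t_0}|^2\le\sum_{t\ne t_0}|G_{t_0}x_{t_0}\cdot G_tx_t| .
$$
If all the vectors $x_t$ belonged to $\Comp(\kappa)$, the right-hand side would be at
most $(M-1)n^2/M$, a contradiction. Thus $\norm{x_t}_1>\kappa$ for some $t$, and
$$
 \norm{x}_1=\frac1M\sum_{t=1}^M\norm{x_t}_1>\frac\kappa M\ge cM^{-49}\norm{x}_2 .
$$
This proves Theorem~\ref{th-many}. Theorem~\ref{th-half} is the case $M=2$, with
$q_{11}=q_{12}=q_{21}=1$ and $q_{22}=-1$, in which \eqref{pairs} has probability at
least $1-n^{-2}$.
\end{proof}

\section{The space $L_2[0,1]$ (proof of Theorem~\ref{th-inf})}\label{sec-inf}

We apply \eqref{two-sums} inside each dyadic block of the Walsh system and assemble
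the blocks in the usual way, by means of a square function.

\begin{proof}[Proof of Theorem~\ref{th-inf}]
For each $k$ choose signs and a permutation of $D_k$ for which \eqref{two-sums} holds
with $K=1$ and with both systems equal to $(w_i)_{i\in D_k}$. When $|D_k|=1$, any
choice works. Together these choices give signs $(\xi_i)_{i\ge0}$ and a permutation
$\pi$ of the non-negative integers. Define
$$
 h_i^{\pm}(x)=
 \begin{cases}
  w_i(2x),&0\le x<1/2,\\
  \pm\xi_iw_{\pi(i)}(2x-1),&1/2\le x<1 .
 \end{cases}
$$
The functions $h_i^+,h_i^-$, $i\ge0$, are $\pm1$-valued and orthonormal. They form a
complete system, because $h_i^++h_i^-$ and $h_i^+-h_i^-$ give complete systems on the
two halves of the interval. Let $E^\pm$ be the closed span of $(h_i^\pm)_{i\ge0}$.

Fix one of the two signs and a finite sum $F=\sum_ia_ih_i^\pm$. Put
$$
 f_k=\sum_{i\in D_k}a_iw_i,\qquad g_k=\sum_{i\in D_k}a_i\xi_iw_{\pi(i)},\qquad
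 f=\sum_kf_k,\qquad g=\sum_kg_k .
$$
Let $p=4/3$. Then $\norm{f}_p,\norm{g}_p\le2\norm{F}_p$. Since $p\le2$, Minkowski's
inequality gives $\sum_k\norm{f_k}_p^2\le\norm{(\sum_kf_k^2)^{1/2}}_p^2$, and similarly
for $g$. Using \eqref{two-sums}, Lemma~\ref{paley} and \eqref{holder}, we obtain
\begin{align*}
 c_1^2\norm{F}_2^2&\le\sum_k\bigl(\norm{f_k}_p^2+\norm{g_k}_p^2\bigr)
 \le C_p^2\bigl(\norm{f}_p^2+\norm{g}_p^2\bigr)\\
 &\le8C_p^2\norm{F}_p^2\le8C_p^2\norm{F}_1\norm{F}_2 .
\end{align*}
Hence $\norm{F}_2\le8C_p^2c_1^{-2}\norm{F}_1$, and this inequality passes to the closure.
\end{proof}

\section{Pairs of bounded systems (proof of Theorem~\ref{th-main})}\label{sec-main}

The following proposition describes where the large coefficients of a compressible
function can be located. It is proved in the last section.

\begin{propo}\label{prop-key}
Let $q\ge8$ be an integer, $\eta=2^{-q}$ and $n\ge\eta^{-22}$. Let $J$ be the largest
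integer with $2^J\le\eta^{20}n$. For every $K$-bounded system $(\varphi_i)_{i\le n}$
there are families $\mathcal A_j$, $2q\le j\le J$, of subsets of $[n]$ with the
following properties, where $s=2^j$.
\begin{enumerate}
\item[(i)] $|\mathcal A_j|\le(n/s)^{24\eta s}$.
\item[(ii)] $|A|\le s^{3/4}n^{1/4}$ for every $A\in\mathcal A_j$.
\item[(iii)] Let $f\in\Comp(\eta^5/K)$ and $u=\widehat f$. Then there are sets
$A_j\in\mathcal A_j$ such that
$$
 |P_Ru|\le7\sqrt\eta,\qquad\text{where}\quad
 R=\bigcup_{j=0}^{2q-1}I_j(u)\ \cup\ \bigcup_{j=2q}^{J}\bigl(I_j(u)\setminus A_j\bigr).
$$
\end{enumerate}
\end{propo}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Choose $\eta=2^{-q}$ so that $2^{-19}\varepsilon^2<\eta\le2^{-18}\varepsilon^2$, and put
$\kappa=\eta^{24}$. We prove the required inequality for all
$f,g\in\Comp(\kappa/K)$. This is enough, since $\kappa\ge2^{-456}\varepsilon^{48}$. We
write $u_i=\ip{f}{\varphi_i}$ and $v_i=\ip{g}{\psi_i}$, so that $|u|,|v|\le1$.

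If $n<\eta^{-46}$, then \eqref{basic} gives $|u|\le\kappa\sqrt n\le\eta$, and the
inequality holds for all $\pi$ and all signs. From now on let $n\ge\eta^{-46}$. Let
$\mathcal A_j$ and $\mathcal B_j$, $2q\le j\le J$, be the families which
Proposition~\ref{prop-key} associates with $(\varphi_i)$ and $(\psi_i)$.

\medskip
\noindent
\underline{\em Step 1: An event for the permutation.}\quad
Let $\Omega_1$ be the event that
\begin{equation}\label{event}
 |\pi(A)\cap B|\le256\,\eta\,2^{\max\{j,l\}}
\end{equation}
for all $2q\le j,l\le J$, all $A\in\mathcal A_j$ and all $B\in\mathcal B_l$.

Fix $j$ and $l$, and put $s=2^{\max\{j,l\}}$, so that $\eta^{-2}\le s\le\eta^{20}n$. The
function $x\ln(n/x)$ increases on $(0,n/e]$. Hence, by (i), there are at most
$(n/s)^{48\eta s}$ pairs $(A,B)$. The number $k=256\eta s$ is a positive integer, and by
(ii)
$$
 \frac{e|A||B|}{kn}\le\frac{e}{256\eta}\Bigl(\frac sn\Bigr)^{1/2}
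 \le\Bigl(\frac sn\Bigr)^{1/4}.
$$
By Lemma~\ref{lem-perm} and the same monotonicity, \eqref{event} fails for some pair
$(A,B)$ with probability at most
$$
 \Bigl(\frac ns\Bigr)^{48\eta s}\Bigl(\frac sn\Bigr)^{64\eta s}
 =\Bigl(\frac ns\Bigr)^{-16\eta s}\le(\eta^2n)^{-16/\eta}\le n^{-8/\eta}.
$$
There are at most $n^2$ pairs $(j,l)$, so $\PP(\Omega_1^c)\le n^{-2/\eta}$.

\medskip
\noindent
\underline{\em Step 2: Sums over small sets.}\quad
We claim that on $\Omega_1$, for all $f,g\in\Comp(\kappa/K)$ and all
$\sigma\subset[n]$ with $|\sigma|\le\eta^{21}n$,
\begin{equation}\label{small-sets}
 \sum_{i\in\sigma}|u_i|\,|v_{\pi(i)}|\le400\sqrt\eta .
\end{equation}
Let $A_j$ and $R$ be the sets given by (iii) for $f$, and let $B_l$ and $R'$ be the
corresponding sets for $g$.

An index outside $I_0(u)\cup\dots\cup I_J(u)$ has rank at least $2^{J+1}>\eta^{20}n$.
By \eqref{ranks}, the sum of $u_i^2$ over such indices $i\in\sigma$ is at most $\eta$.
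By the Cauchy--Schwarz inequality they contribute at most $\sqrt\eta$ to
\eqref{small-sets}. The indices $i\in R$ contribute at most $7\sqrt\eta$. In the same
way, the indices $i\in\sigma$ for which $\pi(i)$ lies in $R'$ or outside
$I_0(v)\cup\dots\cup I_J(v)$ contribute at most $8\sqrt\eta$.

Each of the remaining indices satisfies $i\in I_j(u)\cap A_j$ and
$\pi(i)\in I_l(v)\cap B_l$ for some $2q\le j,l\le J$. By \eqref{event}, for given $j$ and
$l$ the number of such indices is at most
$$
 \min\bigl\{2^{\min\{j,l\}},\ 256\,\eta\,2^{\max\{j,l\}}\bigr\}
 =2^{(j+l)/2}\,\gamma_{j-l},
$$
where
$$
 \gamma_d=\min\bigl\{2^{-|d|/2},\ 256\,\eta\,2^{|d|/2}\bigr\}
 =16\sqrt\eta\;2^{-\left|\,|d|-(q-8)\right|/2}.
$$
Since $\sum_{m\in\mathbb Z}2^{-|m|/2}<6$, we have
$\sum_{d\in\mathbb Z}\gamma_d\le192\sqrt\eta$. Put $\alpha_j=2^{j/2}u^*_{2^j}$ and
$\beta_l=2^{l/2}v^*_{2^l}$. By the Cauchy--Schwarz inequality, applied for each value
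of $j-l$, and by \eqref{ranks}, the remaining indices contribute at most
$$
 \sum_{j,l=2q}^J\gamma_{j-l}\,\alpha_j\beta_l
 \le192\sqrt\eta\,\Bigl(\sum_j\alpha_j^2\Bigr)^{1/2}\Bigl(\sum_l\beta_l^2\Bigr)^{1/2}
 \le384\sqrt\eta .
$$
Adding the contributions gives \eqref{small-sets}.

\medskip
\noindent
\underline{\em Step 3: An event for the signs.}\quad
Define $\theta>0$ by $\theta^2=2/(\eta^{21}n)$, and let $\chi$ be the truncation at the
level $\theta$. Let $\Omega_2$ be the event that
\begin{equation}\label{flat}
 \Bigl|\sum_{i=1}^n\xi_i\,\chi(u_i)\,\chi(v_{\pi(i)})\Bigr|\le2\sqrt\eta
 \qquad\text{for all }f,g\in\Comp(\kappa/K).
\end{equation}
We condition on $\pi$ and apply Lemma~\ref{lem-flat} to the systems $(\varphi_i)$ and
$(\psi_{\pi(i)})$, with $t=\sqrt\eta$. Since
$22\,\theta\sqrt{\kappa n}\le32\,\eta^{3/2}\le\sqrt\eta$, we obtain
$$
 \PP(\Omega_2^c)\le\exp(-\eta^{43}n/8)\le n^{-2/\eta}.
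$$
For the last inequality, write $n=y^{46}$. Then $y\ge1/\eta\ge256$, and therefore
$\eta^{44}n\ge y^2\ge736\ln y=16\ln n$.

\medskip
\noindent
\underline{\em Step 4: Conclusion.}\quad
The event $\Omega_1\cap\Omega_2$ has probability at least
$1-2n^{-2/\eta}\ge1-n^{-1/\varepsilon}$. Suppose that it occurs. Given
$f,g\in\Comp(\kappa/K)$, let
$$
 \sigma=\{i\ :\ |u_i|>\theta\ \text{ or }\ |v_{\pi(i)}|>\theta\}.
$$
Then $|\sigma|\le2/\theta^2=\eta^{21}n$. The difference
$u_iv_{\pi(i)}-\chi(u_i)\chi(v_{\pi(i)})$ vanishes outside $\sigma$. On $\sigma$ its
absolute value is at most $|u_i||v_{\pi(i)}|$, because truncation preserves signs and
does not increase absolute values. By \eqref{small-sets} and \eqref{flat},
$$
 \Bigl|\sum_{i=1}^n\xi_iu_iv_{\pi(i)}\Bigr|\le402\sqrt\eta\le\varepsilon ,
$$
as required.
\end{proof}

\section{Proof of Proposition~\ref{prop-key}}\label{sec-key}

Fix a $K$-bounded system $(\varphi_i)_{i\le n}$ and $\eta=2^{-q}$ as in the proposition.
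Put
$$
 \tau=K\eta^{-4}\qquad\text{and}\qquad h(x)=\sign(x)\max\{|x|-\tau,0\}.
$$
The function $h$ is $1$-Lipschitz and vanishes on $[-\tau,\tau]$. It satisfies
$|h(x)|\le|x|$ and $|x-h(x)|\le\tau$. Moreover, $h^2$ is continuously differentiable,
with derivative $2h$. For a function $z$ we write $h(z)$ for the composition $h\circ z$.

We begin with the selection procedure. It shows that, apart from a set of small total
mass, the coefficients of $f$ in each block are dominated by those of a function built
from this block and the preceding ones.

\begin{lemma}\label{lem-select}
Let $f\in\Comp(\eta^5/K)$, $u=\widehat f$, and let $I_0,\dots,I_J$ be disjoint subsets of
$[n]$. There are numbers $\lambda_i\in[0,1]$, $i\in I_0\cup\dots\cup I_J$, such that the
functions
$$
 z_j=\sum_{i\in I_0\cup\dots\cup I_j}\lambda_iu_i\varphi_i
$$
have the following properties.
\begin{enumerate}
\item[(a)] If $i\in I_j$ and $\lambda_i<1$, then $\eta|u_i|\le|\ip{h(z_j)}{\varphi_i}|$.
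\item[(b)] $\sum_i\lambda_iu_i^2\le4\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z_{-1}=0$. Once $z_{j-1}$ is defined, choose $(\lambda_i)_{i\in I_j}$ to maximize
the function
$$
 \Phi_j(\lambda)=2\eta\sum_{i\in I_j}\lambda_iu_i^2
 -\Bigl\|h\Bigl(z_{j-1}+\sum_{i\in I_j}\lambda_iu_i\varphi_i\Bigr)\Bigr\|_2^2
$$
on the cube $[0,1]^{I_j}$. All the functions involved are bounded, so we may
differentiate under the integral sign. If $\lambda_i<1$, then at the maximum
$$
 0\ge\frac{\partial\Phi_j}{\partial\lambda_i}
 =2\eta u_i^2-2u_i\ip{h(z_j)}{\varphi_i}.
$$
This gives (a) when $u_i\neq0$, and (a) is trivial when $u_i=0$.

The inequality $\Phi_j(\lambda)\ge\Phi_j(0)$ reads
$$
 \norm{h(z_j)}_2^2\le\norm{h(z_{j-1})}_2^2+2\eta\sum_{i\in I_j}\lambda_iu_i^2 .
$$
Let $\Lambda=\sum_i\lambda_iu_i^2$. Summing over $j$ we get
$\norm{h(z_J)}_2^2\le2\eta\Lambda$. On the other hand,
\begin{align*}
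 \Lambda=\ip{f}{z_J}&=\ip{f}{h(z_J)}+\ip{f}{z_J-h(z_J)}\\
 &\le\sqrt{2\eta\Lambda}+\tau\norm{f}_1\le\Bigl(\frac\Lambda2+\eta\Bigr)+\eta .
\end{align*}
Thus $\Lambda\le4\eta$.
\end{proof}

The next lemma replaces most of the coefficients of a sum by a small sample. The
sample need not approximate the sum itself in $L_2$, but it does so after $h$ is
applied. It is essential that the squared error is proportional to the mass of the
sampled part only.

\begin{lemma}\label{lem-sample}
Let $\sigma_1,\sigma_2\subset[n]$ be disjoint, and let $a\in\R^n$ satisfy $|a|\le1$ and
$\supp a\subset\sigma_1\cup\sigma_2$. Then there is $b\in\R^n$ such that
$$
 |\supp b|\le|\sigma_1|+3\eta|\sigma_2|,\qquad|b|\le1/\eta,
$$
and
$$
 \norm{h(Sa)-h(Sb)}_2^2\le24\,\eta^5\,|P_{\sigma_2}a|^2 .
$$
\end{lemma}

\begin{proof}
Let $m=|P_{\sigma_2}a|^2\le1$. Let $\delta_i$, $i\in\sigma_2$, be independent
$0/1$ random variables with mean $\eta$. Put $b_i=\delta_ia_i/\eta$ for $i\in\sigma_2$
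and $b_i=a_i$ otherwise. Then $|b|\le1/\eta$ for every outcome. Write
$$
 z=Sa,\qquad\zeta=Sb-Sa=\sum_{i\in\sigma_2}X_ia_i\varphi_i,\qquad X_i=\delta_i/\eta-1 .
$$
The variables $X_i$ are independent and centered, with $\EE X_i^2\le1/\eta$ and
$|X_i|\le1/\eta$. In particular $\EE X_i^4\le\eta^{-3}$. The function
$V=\sum_{i\in\sigma_2}a_i^2\varphi_i^2$ is bounded by $K^2m$ and has integral $m$.
Almost everywhere we have
$$
 \EE\zeta^2\le\eta^{-1}V\le\eta^{-1}K^2m
 \qquad\text{and}\qquad
 \EE\zeta^4\le3\eta^{-3}V^2\le3\eta^{-3}K^2m\,V .
$$
At the points where $|z|+|\zeta|\le\tau$, both $h(z)$ and $h(z+\zeta)$ vanish. Since
$h$ is $1$-Lipschitz, it follows that everywhere
$$
 |h(z+\zeta)-h(z)|^2\le\zeta^2\,\frac{(|z|+|\zeta|)^2}{\tau^2}
 \le\frac{2}{\tau^2}\,\bigl(z^2\zeta^2+\zeta^4\bigr).
$$
Taking expectations, integrating and using $\norm{z}_2\le1$, we get
$$
 \EE\norm{h(Sb)-h(Sa)}_2^2\le\frac{2K^2}{\tau^2}\Bigl(\frac m\eta+\frac{3m^2}{\eta^3}\Bigr)
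 \le8\,\eta^5m .
$$
Also $\EE\sum_{i\in\sigma_2}\delta_i=\eta|\sigma_2|$. By Markov's inequality, each of the
two non-negative random variables just considered exceeds three times its expectation
with probability at most $1/3$. Any outcome for which neither does so gives the
required vector.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-key}]
We first define the families. Let $2q\le j\le J$, $s=2^j$ and $k=8\eta s$. Note that $k$
is an integer with $1\le k\le s$. Consider the set
$$
 T_j=\{b\in\R^n\ :\ |\supp b|\le k,\ |b|\le1/\eta\}.
$$
It is a union of $\binom nk$ balls of dimension $k$. Therefore it contains a
$\rho_j$-net $\mathcal N_j$, with $\rho_j=s/(\eta n)$, such that
$$
 |\mathcal N_j|\le\Bigl(\frac{en}{k}\Bigr)^k\Bigl(\frac{3n}{s}\Bigr)^k
 \le\Bigl(\frac2\eta\cdot\frac{n^2}{s^2}\Bigr)^k\le\Bigl(\frac ns\Bigr)^{3k}.
$$
Here we used $n/s\ge\eta^{-20}$. Define $t_j>0$ by $t_j^2=\eta^{-2}s^{-3/4}n^{-1/4}$, and
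let $\mathcal A_j$ consist of the sets
$$
 A_j(b)=\{i\in[n]\ :\ |\ip{h(Sb)}{\varphi_i}|>t_j\},\qquad b\in\mathcal N_j .
$$
Since $3k=24\eta s$, property (i) holds. For $b\in\mathcal N_j$ we have
$\norm{h(Sb)}_2\le|b|\le1/\eta$. Hence Bessel's inequality gives
$|A_j(b)|\le\eta^{-2}t_j^{-2}=s^{3/4}n^{1/4}$, which is (ii).

It remains to verify (iii). Let $f\in\Comp(\eta^5/K)$, $u=\widehat f$ and $I_j=I_j(u)$.
Let $\lambda_i$ and $z_j$ be given by Lemma~\ref{lem-select}. Fix $2q\le j\le J$ and put
$$
 \sigma_1=I_0\cup\dots\cup I_{j-q},\qquad
 \sigma_2=I_{j-q+1}\cup\dots\cup I_j,\qquad m_j=|P_{\sigma_2}u|^2 .
$$
Then $|\sigma_1|\le2\eta s$ and $|\sigma_2|\le2s$. Each block is a part of $\sigma_2$ for at
most $q$ values of $j$, so
\begin{equation}\label{overlap}
 \sum_{j=2q}^Jm_j\le q\le1/\eta .
\end{equation}
We apply Lemma~\ref{lem-sample} to the coefficient vector of $z_j$. The resulting vector
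has at most $2\eta s+6\eta s=k$ nonzero coordinates, and so it belongs to $T_j$. Let
$b^{(j)}\in\mathcal N_j$ be within distance $\rho_j$ of it. Since $h$ is $1$-Lipschitz and
$S$ is an isometry,
\begin{equation}\label{approx}
 \norm{h(z_j)-h(Sb^{(j)})}_2^2\le48\,\eta^5m_j+2\rho_j^2 .
\end{equation}
We take $A_j=A_j(b^{(j)})$, and divide the set $R$ into three parts.

First, let $R_j$ be the set of those $i\in I_j\setminus A_j$ for which $\lambda_i<1$. By
Lemma~\ref{lem-select}(a) and the definition of $A_j$, every $i\in R_j$ satisfies
$$
 \eta|u_i|\le\bigl|\ip{h(z_j)-h(Sb^{(j)})}{\varphi_i}\bigr|+t_j .
$$
Note that $st_j^2=\eta^{-2}(s/n)^{1/4}$ and $\rho_j^2\le\eta^{-2}(s/n)^{1/4}$. Thus Bessel's
inequality and \eqref{approx} yield
$$
 \eta^2\sum_{i\in R_j}u_i^2\le96\,\eta^5m_j+4\rho_j^2+2st_j^2
 \le96\,\eta^5m_j+6\,\eta^{-2}\Bigl(\frac{2^j}{n}\Bigr)^{1/4}.
$$
Since $2^J\le\eta^{20}n$, we have $\sum_{j\le J}(2^j/n)^{1/4}\le7\eta^5$. Together with
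\eqref{overlap} and $\eta\le2^{-8}$, this gives
$$
 \sum_{j=2q}^J\ \sum_{i\in R_j}u_i^2\le96\,\eta^2+42\,\eta\le43\,\eta .
$$

Second, by Lemma~\ref{lem-select}(b), the sum of $u_i^2$ over all indices with
$\lambda_i=1$ is at most $4\eta$.

Third, the blocks $I_0,\dots,I_{2q-1}$ contain fewer than $\eta^{-2}$ indices, and
$|u_i|\le\eta^5$ by \eqref{basic}. The sum of $u_i^2$ over these blocks is therefore at
most $\eta$.

The three parts cover $R$. Hence $|P_Ru|^2\le48\,\eta$, which proves (iii).
\end{proof}

\end{document}
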